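\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\OO}{{\cal O}}
\newcommand{\GG}{{\cal G}}
\newcommand{\PP}{{\cal P}}
\newcommand{\FF}{{\cal F}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\begin{document}

\title{Automorphy of the Odd Symmetric Products of the Kloosterman Sheaf over {\bf Z}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fu and Wan conjectured that the product over all primes of the $L$-functions of the $k$-th symmetric product of the Kloosterman sheaf is automorphic. We prove this for the classical Kloosterman sums and every odd $k$. The motive attached to the $k$-th moment corresponds to a cuspidal automorphic representation of $\GL_{(k-1)/2}$ over $\Q$, so its $L$-function is entire. We also prove that for odd $k\geq 7$ its $2$-adic Galois representation has open image in the group of orthogonal similitudes.
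\end{abstract}

\sect{0. Introduction}

Let $p$ be a prime and let $\psi$ be a nontrivial additive character of ${\bf F}_p$. The Kloosterman sums
$$\sum_{y\in{\bf F}_q^\ast}\psi({\rm Tr}_{{\bf F}_q/{\bf F}_p}(y+x/y))$$
are, up to sign, the Frobenius traces of Deligne's sheaf ${\rm Kl}_2$ on ${\bf G}_{m,{\bf F}_p}$. The $L$-function $L_p(k,s)$ of $\Sym^k{\rm Kl}_2$ is a polynomial in $p^{-s}$ with integer coefficients. Fu and Wan [FW] showed that
$$\zeta_k(s)=\prod_pL_p(k,s)$$
is the zeta function of a virtual scheme over $\Z$, and conjectured that it is automorphic. This is elementary for $k\leq4$. The cases $k=5$ and $k=6$ are settled in [PTV] and [HS]. The cases $k=7$ and $k=8$, conjectured by Evans, are settled by Yun and Vincent [Y]. For general $k$, Fres\'an, Sabbah and Yu [FSY] computed the Hodge numbers of the underlying motive, and deduced from a theorem of Patrikis and Taylor [PT] that it is potentially automorphic. This gives meromorphic continuation and a functional equation. It does not exclude poles, and it does not produce an automorphic form over $\Q$.

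In this paper we prove the conjecture for odd $k$. Write $k=2n+1\geq3$, and put
$$G(y)=\sum_{i=1}^k(y_i+y_i^{-1}),\qquad {\cal K}=\{y\in{\bf G}_m^k\mid G(y)=0\}.$$
The symmetric group $\mathfrak S_k$ and the involution $\iota:y\mapsto-y$ act on ${\cal K}$. Let $V_{k,l}$ be the part of ${\rm gr}^W_{k-1}H^{k-1}({\cal K}_{\overline\Q},\Q_l)(-1)$ which is fixed by $\iota$ and on which $\mathfrak S_k$ acts by the sign. We use the following results of [FSY] \S\S1, 5.

\medskip
(a) $V_{k,l}$ has dimension $n$ and Hodge--Tate weights $2,4,\ldots,2n$. It carries a perfect symmetric pairing with values in $\Q_l(-k-1)$.

(b) If $p\not=l$, and $p=2$ or $p>k$, then $V_{k,l}$ is unramified at $p$, and $L_p(k,s)=(1-p^{-s})\det(1-F_pp^{-s},V_{k,l})$, where $F_p$ is the geometric Frobenius.

(c) If $p\not=l$ is odd, inertia at $p$ acts through a group of order at most $2$. The multiplicity of $-1$ is the number of odd $j\in[1,k]$ with ${\rm ord}_p(j)$ odd.

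(d) The semisimplifications of the $V_{k,l}$ form a strictly compatible system, the case $p=l$ included. Over some totally real field they become sums of automorphic representations. (See also [PT] 2.1 and 2.2.)

\medskip\noindent
Denote by $L(V_k,s)$ the $L$-function of this system. Our main result is the following.

\head{Theorem 0.1.} For every odd $k=2n+1\geq3$, there is a self-dual cuspidal automorphic representation $\pi_k$ of $\GL_n({\bf A}_\Q)$ such that
$$L(V_k,s)=L(\pi_k,s-n-1).$$
In particular $L(V_k,s)$ is entire, and up to the Euler factors at the odd primes $p\leq k$ we have
$$\zeta_k(s)=\zeta(s)^{-1}L(\pi_k,s-n-1)^{-1}.$$

\head{Theorem 0.2.} For every odd $k\geq7$, the image of $G_\Q=\Gal(\overline\Q/\Q)$ is open in the group of orthogonal similitudes of $V_{k,2}$.

\bigskip
The proofs take place at $l=2$, where the residual representation is trivial. In \S1 we compute the Galois action on Lefschetz thimbles modulo $4$, using the action on the fundamental group of a punctured line in the manner of Ihara [I]. This gives irreducibility and Theorem 0.2. In \S\S2--4 we prove a lifting theorem for ordinary representations with pro-$2$ image. In \S5 we apply it to $V_{k,2}$, which is ordinary by a theorem of Haessig [H].

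The closest earlier work on the lifting theorem is that of Thorne [T3]. He shows in rank two that modularity passes between representations congruent modulo a high power of $l$, and that the power is unchanged by suitable base changes. The idea of combining uniform bounds on Selmer groups with Hensel's lemma is his. Our two representations are not close to each other. We join them by a family over a disc, which exists modulo $2^N$ after a solvable base change, and apply Hensel's lemma along the family. Our use of Taylor--Wiles primes follows Pan [P] and Newton and Thorne [NT1].

\head{Remark 0.3.} We do not prove the conjecture for even $k$, nor for Kloosterman sums in several variables. For even $k$ the motive has unipotent ramification, and it is not ordinary at $2$ already for $k=6$, so Theorem 2.1 below does not apply.

\sect{1. The Galois Action on Lefschetz Thimbles}

In this section $k\geq7$ is odd and $V=V_{k,2}$. We prove the following.

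\head{Proposition 1.1.} (i) The image of $G_\Q$ in $\GL(V)$ is a pro-$2$ group.

(ii) Every open subgroup of $G_\Q$ acts absolutely irreducibly on $V$.

\bigskip
The function $G$ is nondegenerate at infinity, and the origin is interior to its Newton polytope. Its critical points $(\pm1,\ldots,\pm1)$ are nondegenerate. The critical values are the numbers $2j$, with $j$ odd and $|j|\leq k$. Hence the relative homology groups $H_k({\bf G}_m^k,G^{-1}(x);\Q_2)$ are the stalks of a lisse sheaf on the complement of the critical values in ${\bf A}^1_\Q$, and they have bases of Lefschetz thimbles. Let $H$ be the sign part of the stalk at $x=0$, and let $H^\pm$ be the eigenspaces of $\iota$. Since $H^{k-1}({\bf G}_m^k)$ has weight $2k-2$, the exact sequence of the pair shows that a Tate twist of $V$ is a subquotient of $H^+$ or of $H^-$.

The two vanishing cycles of $y+y^{-1}$ coincide, so its Seifert matrix is $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$. By the Thom--Sebastiani formula, the thimbles and the Seifert matrix of $G$ are the $k$-th tensor powers of those of $y+y^{-1}$. By the Koszul rule, the sign part consists of the symmetric tensors. So $H$ has a basis $(\Delta_j)$, where $\Delta_j$ is the sum of the thimbles over $2j$. Define operators $e$ and $f$ by
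$$e\Delta_j=\frac{k+j+2}2\,\Delta_{j+2},\qquad f\Delta_{j+2}=\frac{k-j}2\,\Delta_j,\eqno(1)$$
and put $\Sigma=\exp(2e)+\exp(2f)$. By the Picard--Lefschetz formula, the monodromy around $2j$ is
$$T_j=1-{\rm pr}_j\Sigma,$$
where ${\rm pr}_j$ is the projection onto $\Delta_j$. (Confer [AGV] Chapters 1--2.)

Intersecting the boundaries of thimbles gives a pairing on $H$ with radical $\ker\Sigma$. It is invariant under $\iota$, and under $G_\Q$ up to a Tate twist. The operator $-\exp(-2f)\exp(2e)$ is the $k$-th symmetric power of a nontrivial unipotent $2\times2$ matrix. So $\dim\ker\Sigma=1$.

The two coefficients in (1) are both odd if $j+2\equiv k\pmod4$, and both even otherwise. We call $\{j,j+2\}$ a {\it block} if $j>0$ and $j+2\equiv k\pmod4$. If $k\equiv1\pmod4$, we also call $\{1\}$ a block. The blocks partition the positive indices. Fix a prime $p$ with $k/3<p\leq k$, and let $B_\ast$ be the block containing $p$.

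Rescale the basis to $u_j=c_j\Delta_j$, with $c_j=c_{-j}\in\Q_2^\ast$, as follows. Within a block, the coefficients of $e$ and $f$ remain units. Between two adjacent blocks, the coefficient directed away from $B_\ast$ is a unit, and the opposite coefficient is therefore even. The negative indices behave as the mirror image. Both coefficients between $-1$ and $1$ equal $(k+1)/2$.

Let $\Lambda=\bigoplus\Z_2u_j$. The integer ${\rm ord}_2(2^m/m!)$ is the sum of the binary digits of $m$. Hence $\Sigma/2$ preserves $\Lambda$, and it acts on $\Lambda/2$ as
$$\overline\Sigma=1+\sum_{m=1,2,4,8,\ldots}(e^m+f^m).$$
Define endomorphisms of $\Lambda/2$ by
$$X_2=1+\sum_{m=1,4,16,\ldots}(e^m+f^m),\qquad X_q={\rm diag}({\rm ord}_q(j))\cdot\overline\Sigma\quad(q\hbox{ an odd prime}).$$
For $a\in\Q^\ast$, let $\kappa_\sigma(a)\in{\bf F}_2$ be the Kummer character of $\sqrt a$.

\head{Lemma 1.2.} The group $G_\Q$ preserves $\Lambda$ and acts trivially on $\Lambda/2$. An element $\sigma\in G_{\Q(\sqrt{-1})}$ acts on $\Lambda/4$ as
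$$1+2\sum_{q\ {\rm prime}}\kappa_\sigma(q)X_q.$$

\head{Proof.} Each $T_j$ is trivial on $\Lambda/2$. So an element $w$ of the geometric fundamental group, with winding number $n_j$ around $2j$, acts on $\Lambda/4$ as $1+2\sum_j n_j{\rm pr}_j\overline\Sigma$.

Take the tangential base point at $2j$ defined by the parameter $(2j-x)/2j$, and the path from it to $0$ which defines $\Delta_j$. Then $\sigma$ changes this path by a loop $w$. Considering the functions $\sqrt{x-2j'}$, we see that $n_j$ is even, and that $n_{j'}\equiv\kappa_\sigma(j'(j'-j))\pmod 2$ for $j'\not=j$.

At the tangential base point, the line spanned by $\Delta_j$ is the image of $T_j-1$, so it is stable under $G_\Q$. The local equation at each critical point over $2j$ is $\sum\pm z_i^2=x-2j$. By [SGA 7] XV, the character $\chi_j$ of this line is therefore a power of the cyclotomic character times the quadratic character of $\sqrt{\pm2j}$. We obtain
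$$\sigma u_j=\chi_j(\sigma)\,w\,u_j,$$
which proves the first assertion.

On $G_{\Q(\sqrt{-1})}$ the cyclotomic character is $1$ modulo $4$, and the signs play no role. So $(\sigma-1)/2$ has diagonal entries $\kappa_\sigma(2j)$ and off-diagonal entries $\kappa_\sigma(j'(j'-j))\overline\Sigma_{j'j}$ modulo $2$. If $\overline\Sigma_{j'j}\not=0$ and $j'\not=j$, then $|j'-j|=2m$ with $m$ a power of $2$. In this case ${\rm ord}_2(2m)$ is odd exactly when $m$ is a power of $4$. The formula follows.

\bigskip
Up to sign, $\iota u_j$ is a monodromy translate of $u_{-j}$. So $\iota$ preserves $\Lambda$, and $\iota u_j\equiv u_{-j}$ modulo $2$. It follows that $H^\pm$ has dimension $n+1$, and that the reduction of $\Lambda\cap H^\pm$ is the subspace $M\subset\Lambda/2$ with basis $b_j=u_j+u_{-j}$ $(j>0)$. The primes are independent modulo squares in $\Q(\sqrt{-1})$. Hence the reduction of any subrepresentation of $H^\pm$ is stable under every $X_q$. Here and below we allow finite extensions of the coefficient field.

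The blocks above $B_\ast$ span a submodule $M_1$ of $M$, and the blocks below $B_\ast$ span a submodule $M_2$. Each is filtered by its blocks. On the graded piece attached to $B=\{j,j+2\}$ we have
$$X_2=\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad X_q=\begin{pmatrix}{\rm ord}_q(j)&{\rm ord}_q(j)\\{\rm ord}_q(j+2)&{\rm ord}_q(j+2)\end{pmatrix}.$$
So all the $X_q$ kill $s_B=b_j+b_{j+2}$ in this piece. The quotient by $s_B$ is given by the character
$$\theta_B(\sigma)=\kappa_\sigma(j(j+2)),$$
which is nonzero. If $\{1\}$ is a block, all the $X_q$ kill $b_1$.

Call a number {\it odd} if it is congruent to $-1$ modulo twice the maximal ideal of $\overline\Z_2$. We have shown that the number of odd eigenvalues of $\sigma\in G_{\Q(\sqrt{-1})}$ on $H^\pm$ is the number of two-element blocks with $\theta_B(\sigma)=1$. The other eigenvalues are negatives of odd numbers. Choose $\sigma_p$ in this group such that, for primes $q\leq k$, we have $\kappa_{\sigma_p}(q)=1$ only for $q=p$. Then $\sigma_p$ has exactly one odd eigenvalue on $H^\pm$.

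\head{Lemma 1.3.} If $U\subset H^\pm$ is stable under $G_{\Q(\sqrt{-1})}$ and $\sigma_p$ has an odd eigenvalue on $U$, then $U=H^\pm$.

\head{Proof.} The operator $X_p$ is an idempotent on $M$ with image spanned by $b_p$. So the reduction $\overline U$ contains $b_p$.

Let $B'$ be a block adjacent to a two-element block $B$, and farther from $B_\ast$ than $B$. The operator $X_2$ contains the terms $m=1$, but no terms with $m=2$ or $m=3$. So the component of $X_2s_B$ in $B'$ is the single vector $b_{j'}$ whose index is adjacent to $B$. Together with the matrices above, this shows that $X_2$ is a regular nilpotent operator on $M/M_1$ and on $M/M_2$, with cyclic vector $b_p$. Hence $\overline U$ surjects onto $M/M_1$ and $M/M_2$. Moreover each nonzero $M_i$ has a unique simple quotient, which comes from its block adjacent to $B_\ast$.

Suppose $\overline U\not=M$, and take a simple quotient of $M/\overline U$. Neither $M_1$ nor $M_2$ maps to zero in it, so it is a quotient of both. The block $\{1\}$ has character zero and the others do not. So $B_\ast=\{x-1,x+1\}$ with $x\geq6$, and the blocks $\{x-5,x-3\}$ and $\{x+3,x+5\}$ have the same character. This means that
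$$(x^2-9)(x^2-25)=(x^2-17)^2-64$$
is a square. But $a^2-64$ is not a square for $a>17$. This is a contradiction.

\head{Proof of Proposition 1.1.} Part (i) follows from Lemma 1.2.

Let $H'$ be the quotient of $H^\pm$ by the radical of the pairing. The radical is a proper subrepresentation, so by Lemma 1.3 the odd eigenvalue of $\sigma_p$ occurs in $H'$. Suppose $U$ is a nonzero proper $G_{\Q(\sqrt{-1})}$-stable subspace of $H'$. By Lemma 1.3, $\sigma_p$ has no odd eigenvalue on $U$ or on $U^\perp$. But $U^\perp$ is a Tate twist of the dual of $H'/U$, which has one. So $H'$ is absolutely irreducible, of dimension at least $n$. A twist of $V$ is a subquotient of dimension $n\geq3$ of the $(n+1)$-dimensional space $H^\pm$. Hence $V$ is absolutely irreducible under $G_{\Q(\sqrt{-1})}$.

The restriction of $V$ to an open normal subgroup is multiplicity free, since the Hodge--Tate weights are distinct. Suppose it is reducible. Then $V|_{G_{\Q(\sqrt{-1})}}$ is induced from a proper subgroup, and by (i) it is induced from a subgroup of index $2$. So $n$ is even, and $V\cong V\otimes\chi$ for a quadratic character $\chi$ of $G_{\Q(\sqrt{-1})}$. Whenever $\chi(\sigma)=-1$, exactly $n/2$ eigenvalues of $\sigma$ on $V$ are odd. There are only $n/2\geq2$ two-element blocks, so all of them satisfy $(-1)^{\theta_B}=\chi$. This is impossible, because $\theta_B(\sigma_p)=1$ only for $B=B_\ast$.

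\head{Proof of Theorem 0.2.} By Proposition 1.1 (ii), the derived Lie algebra $\mathfrak g$ of the image is semisimple and acts irreducibly. By (c), it is normalized by a reflection coming from inertia at $p$. An irreducible semisimple Lie algebra normalized by a reflection is $\mathfrak{sl}_n$ or $\mathfrak{so}_n$ ([K] Theorem 1.4). So $\mathfrak g=\mathfrak{so}(V)$ by (a). The similitude character also has open image, and the theorem follows.

\sect{2. An Approximate Family of Galois Representations}

Fix an isomorphism $\overline\Q_2\cong{\bf C}$, and let $\epsilon$ be the $2$-adic cyclotomic character. A representation of $G_F$, for a CM field $F$, is called {\it automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n({\bf A}_F)$. This section and the next two prove the following.

\head{Theorem 2.1.} Let $F$ be a CM field containing $\sqrt{-1}$ and $\sqrt{-7}$, and let $n\geq2$. Let $\rho_0,\rho_1:G_F\to\GL_n(\overline\Q_2)$ be continuous representations with $\rho_i^c\cong\rho_i^\vee\otimes\epsilon^{1-n}$. Assume the following.

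(i) Each $\rho_i$ has pro-$2$ image and is irreducible on every open subgroup.

(ii) Each $\rho_i$ is unramified almost everywhere, and has finite inertia at every place prime to $2$.

(iii) For each $v|2$, there are integers $h_{v,1},\ldots,h_{v,n}$ with $h_{v,a+1}\geq h_{v,a}+2$ such that, on an open subgroup of the inertia group at $v$, each $\rho_i$ is conjugate to an upper triangular representation with diagonal $(\epsilon^{-h_{v,1}},\ldots,\epsilon^{-h_{v,n}})$.

(iv) $\rho_0$ is automorphic, and $\rho_1$ becomes automorphic over some CM extension of $F$.

\noindent Then $\rho_1$ is automorphic.

\bigskip
By (i) and [BLGGT] Lemma 2.2.2, we may replace the maximal totally real subfield $F^+$ by a solvable totally real extension, and $F$ by the compositum. Such extensions exist with prescribed completions at finitely many places ([CHT] Lemma 4.1.2). So we assume that the $\rho_i$ are unramified outside $2$.

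The hypothesis on $F$ implies that $F/F^+$ is unramified at all finite places, that the places above $2$ split in $F$, and that $[F^+:\Q]$ is even. For a place $v$ of $F^+$ which splits in $F$, we choose a place of $F$ above it and denote the common decomposition group by $G_v$.

Let $E/\Q_2$ be a large finite extension, with ring of integers $\OO$ and uniformizer $\varpi$. Let $\GG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of [CHT] \S2.1, in which $\jmath(g,a)\jmath^{-1}=(a\,{}^tg^{-1},a)$. By (iv) and [BLGGT] Theorem 2.1.1, the pairing which expresses conjugate self-duality is symmetric. After enlarging $E$ there is a stable self-dual lattice: take the midpoint between a stable norm and its dual. So each $\rho_i$ extends to $G_{F^+}\to\GG_n(\OO)$. The two extensions have the same multiplier, and they send complex conjugations to elements $(g,1)\jmath$ with $g$ symmetric.

For an $\OO$-algebra $B$, let $\PP(B)\subset\GG_n(B)$ be the group of elements $(g,a)$ and $(gw_0,a)\jmath$, where $g$ is upper triangular unipotent modulo $\varpi$, $a\equiv1$ modulo $\varpi$, and $w_0$ is the antidiagonal permutation matrix. The reduction of $\PP(\OO)$ is a Sylow $2$-subgroup. So by (i) we may assume that both $\rho_i$ take values in $\PP(\OO)$.

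Put $A=\OO\langle t\rangle$. For each $\gamma\in G_{F^+}$, interpolating the matrices of $\rho_0(\gamma)$ and $\rho_1(\gamma)$ linearly in $t$ gives an element of $\PP(A)$. If $\gamma$ is a complex conjugation, this element is an involution. Thus at each real place $v$ we get a homomorphism $r_v:G_v\to\PP(A)$ which specializes to $\rho_i$ at $t=i$.

\head{Lemma 2.2.} After a solvable base change, there is for each $v|2$ a continuous homomorphism $r_v:G_v\to1+\varpi M_n(A)$ which specializes to $\rho_i$ at $t=i$. It is conjugate over $A[1/2]$ to an upper triangular representation whose $a$-th diagonal entry is $\epsilon^{-h_{v,a}}$ times an unramified character.

\head{Proof.} The flags in (iii) are unique, hence stable under $G_v$. After a base change, the diagonal characters of both $\rho_i$ have the stated form. Interpolate their unramified parts linearly.

Let $\chi$ be the ratio of the $a$-th diagonal character to the $a'$-th, with $a<a'$. On inertia, $\chi\epsilon^{-1}$ is a nontrivial power of $\epsilon$. So $H^2(G_v,A[1/2](\chi))=0$ by local duality. We now construct the remaining entries one superdiagonal at a time. Choose continuous functions with the prescribed values at $t=0,1$. The obstruction to multiplicativity is a $2$-cocycle with values in a sum of modules $t(t-1)A[1/2](\chi)$. It can therefore be removed without changing the values at $t=0,1$.

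Finally, join the two triangularizing bases by an element of ${\rm SL}_n(E[t])$, and conjugate by it. The resulting representation maps an open subgroup into $1+\varpi M_n(A)$, so a further base change suffices. The families at the conjugate places are obtained by conjugating by interpolating elements of $\PP(A)$.

\bigskip
Let $\Gamma$ be the image of $G_{F^+}$ under $(\rho_0,\rho_1,\epsilon)$, and let $\Gamma^0$ be the image of $G_F$. The Lie algebra of $\Gamma$ is reductive. By (i), its center acts by scalars in each $\rho_i$, and its derived algebra acts irreducibly. By (iii) and Sen's theorem, the derived algebraic group contains elements with distinct eigenvalues in both $\rho_i$. So we can choose $\gamma_0,\gamma_1,\ldots,\gamma_{n^2}\in\Gamma^0$ with the following properties, for $i=0$ and $i=1$.

\medskip
(A) $\rho_i(\gamma_0)$ is scalar, and $\epsilon(\gamma_0)\not=1$.

(B) For $1\leq a\leq n^2$, we have $\epsilon(\gamma_a)=1$, and $\rho_i(\gamma_a)$ has distinct eigenvalues. These $n^2$ matrices span $M_n(E)$.

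\medskip
Let $\gamma_a(t)$ be the interpolating matrices. Let $\delta(t)\in A$ be the product of the discriminants of the $\gamma_a(t)$ $(a\geq1)$ and of the Gram determinant $\det(\tr\,\gamma_a(t)\gamma_{a'}(t))_{a,a'\geq1}$. Then $\delta(0)\delta(1)\not=0$. For a large integer $C_0$, the affinoid
$$D=\{t:\ |t|\leq1,\ |\delta(t)|\geq|2|^{C_0}\}$$
is the unit disc minus finitely many disjoint small discs. So it is connected, and it contains $0$ and $1$.

Let $\widetilde\Gamma\subset\PP(A)\times\Gamma$ be the closed subgroup generated by the interpolating lifts of the $\gamma_a$ and of a finite generating set of $\Gamma$, together with the images of the $r_v$ for $v|2\infty$. Let $\widetilde\Gamma_N$ be its image in $\PP(A/2^N)\times\Gamma$. The group $\PP(A/2^N)$ is solvable of $2$-power exponent, so its finitely generated subgroups are finite. Hence $\widetilde\Gamma_N$ is an extension of $\Gamma$ by a finite $2$-group.

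The next lemma is the method of Scholz and Reichardt, made easy by the freedom to change the base field.

\head{Lemma 2.3.} For each $N$, there are a tower of totally real quadratic extensions $F_N^+/F^+$, split at all places above $2$, and a surjection $G_{F_N^+}\to\widetilde\Gamma_N$ which lifts the natural map to $\Gamma$. The surjection is unramified outside $2\infty$. At each place above a place $v|2\infty$, it restricts to a conjugate of $r_v$ modulo $2^N$.

\head{Proof.} Factor $\widetilde\Gamma_N\to\Gamma$ into central extensions $\Gamma''\to\Gamma'$ by $\Z/2$. Suppose we have a surjection $G_L\to\Gamma'$ whose restrictions at the places above $2\infty$ are induced by conjugates of the $r_v$.

The obstruction to lifting it to $\Gamma''$ lies in ${\rm Br}(L)[2]$, and it is trivial at those places. Choose a quadratic extension $L'/L$ which is split above $2\infty$, nonsplit wherever the obstruction is nontrivial, and ramified at one new prime. Over $L'$ the map to $\Gamma'$ is still surjective, and it lifts to $\Gamma''$. By weak approximation, we can twist the lift by a quadratic character so that it has the required restrictions above $2\infty$ and is ramified at one more new prime. It is then surjective.

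At the end, the inertia groups at odd places have finite cyclic image of $2$-power order. Further quadratic extensions of the same kind, ramified at these places, remove this ramification by Abhyankar's lemma.

\bigskip
From now on a {\it constant} is a positive integer which depends only on the choices made before Lemma 2.3. In particular it does not depend on $N$ or on $F_N^+$. The letter $C$ denotes a constant, not always the same one. We replace $F^+$ by $F_N^+$, and let
$$r:G_{F^+}\to\PP(A/2^N)$$
be the resulting representation. It specializes to $\rho_i$ modulo $2^N$ at $t=i$.

\sect{3. Taylor--Wiles Primes along the Family}

For $v|2$, choose $b$ so that $2^{n+1}$ divides the $b$-th power of the maximal ideal of $F_v^+$. Let $I_v'$ be the open subgroup of inertia which corresponds by class field theory to the $b$-th higher unit group. As in [ACC] \S6.2, we express ordinarity by the equations
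$$\prod_{a=1}^n\bigl(\rho(\sigma_a)-\epsilon(\sigma_a)^{-h_{v,a}}\bigr)=0\qquad(\sigma_1,\ldots,\sigma_n\in I_v').\eqno(2)$$

Let $\rho$ be a deformation, over an Artin local $E$-algebra, of a specialization of $r_v$. Then (2) holds if and only if $\rho$ is triangular with diagonal $(\epsilon^{-h_{v,a}})_a$ on inertia. Sufficiency is clear. For necessity, choose $\sigma\in I_v'$ with $\epsilon(\sigma)$ of infinite order. Taking all $\sigma_a=\sigma$ shows that $\rho(\sigma)$ is diagonalizable, with $n$ eigenlines. Taking all but the $a$-th equal to $\sigma$ shows that $\rho(\sigma_a)-\epsilon(\sigma_a)^{-h_{v,a}}$ maps the sum of the first $a$ eigenlines into the sum of the first $a-1$. This flag is unique, hence stable under $G_v$. Finally, a character of finite order does not deform in characteristic $0$.

Let $K$ be the kernel of $G_F\to\widetilde\Gamma_N$. Let $L$ be the maximal abelian extension of exponent $2^N$, unramified outside $2$, of the finite extension of $F$ cut out by $r$ and $\epsilon$ modulo $2^N$. Choose $g_a\in G_F$ above the interpolating lift of $\gamma_a$. Let $Q$ be the finite set of pairs $(a,\kappa)$, where $1\leq a\leq n^2$ and $\kappa\in K$ runs through representatives of the image of $K$ in $\Gal(L/F)$.

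For each $m\geq N$, use Chebotarev's theorem to choose distinct odd places of $F^+$, split in $F$ and indexed by $Q$, such that the Frobenius element $\phi_q$ at $q=(a,\kappa)$ equals $\kappa g_a$ in $\Gal(L(\zeta_{2^m})/F)$. Call this set of places $Q_m$. Their norms are $1$ modulo $2^m$, and $r(\phi_q)=\gamma_a(t)$. Let $\tau_q$ be a generator of tame inertia at $q$. Put
$$s=n^2+n|Q|.$$

For a classical point $z\in D$, let $\OO_z$ be the ring of integers of its field. Put $W=M_n(\OO_z)$ and $W_j=W/2^j$. For $j\leq N$, the group $G_{F^+}$ acts on $W_j$ through the adjoint action of the specialization $r_z$. The trace form makes $W_j$ self-dual. Let $Y$ be the module of cocycles with values in $W_N$, unramified outside $2\infty Q_m$, for which the corresponding first order deformation of $r_z$ satisfies (2) at every $v|2$.

\head{Proposition 3.1.} There is a constant $C$ such that, for all $N>C$, $m\geq N$ and $z\in D$, the module $2^CY$ is generated by $s$ elements.

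\head{Proof.} We first define free $\OO_z$-modules $Z_v$ of local cocycles.

For $v|2$, let $Z_v$ consist of the cocycles $G_v\to W$ of the representation $r_v(z)$ which satisfy the linearization of (2). The upper nilpotent subalgebra has vanishing $H^2$ after inverting $2$. By the description of (2) above and the local Euler characteristic formula, $Z_v$ has rank $n^2+[F_v^+:\Q_2]\,n(n-1)/2$.

For $v$ real, let $Z_v$ consist of all cocycles $G_v\to W$. Its rank is $n(n+1)/2$.

For $q=(a,\kappa)$, let $Z_q$ consist of the pairs $(x(\phi_q),x(\tau_q))\in W^2$ such that $x(\tau_q)$ commutes with $\gamma_a(z)$. Its rank is $n^2+n$, and its elements define cocycles modulo $2^N$.

Each $Z_v$ is the solution module of a system of linear equations with coefficients in $A$, and the system has constant rank on $D$. So its nonzero elementary divisors at $z$ divide $2^C$. The constant is uniform, since only finitely many systems occur up to conjugation. Let $Y_j$ be the module of global cocycles in $W_j$, unramified outside $2\infty Q_m$, whose restrictions lie in $Z_v/2^j$ for all $v|2\infty Q_m$. We have shown that $2^CY\subset Y_N$. Since the $Z_v$ are saturated, we also have $Y_j\cong Y_N[2^j]$.

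Let $Y_j^\perp\subset H^1(F^+,W_j(1))$ be the dual Selmer group. Normalize the length $\ell$ so that $\ell(\OO_z/2)=1$. The sum of the numbers ${\rm rank}\,Z_v-n^2$ is $n|Q|$. So the Greenberg--Wiles formula ([NSW] 8.7.9) gives
$$\ell(Y_j)=js+\ell(Y_j^\perp)-\ell(H^0(F^+,W_j(1))).\eqno(3)$$
The element $g_0$ acts on $W_j(1)$ as the scalar $\epsilon(\gamma_0)\not=1$. So the last length in (3) is at most $C$.

We claim that $2^CY_j^\perp=0$. A class in $Y_j^\perp$ is unramified at $Q_m$. So the restriction to $G_F$ of a representing cocycle $x$ factors through $\Gal(L/F)$. For $q=(a,\kappa)$, pair $x$ with the element $(0,\gamma_a(z))$ of $Z_q$. We get
$$\tr\bigl((x(\kappa)+x(g_a))\gamma_a(z)\bigr)=0.$$
Hence $\tr(x(\kappa)\gamma_a(z))=0$ for all $a\geq1$ and all $\kappa\in K$. By the definition of $D$, the cocycle $x'=2^{C_0}x$ vanishes on $K$. The element $g_0$ is central in $G_F/K$. Comparing $x'(g_0g)$ with $x'(gg_0)$ gives
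$$(\epsilon(\gamma_0)-1)x'(g)=(g-1)x'(g_0)\qquad(g\in G_F).$$
Since $[F:F^+]=2$, the claim follows.

Now let $C\leq j\leq j'\leq N$, so that $2^j$ kills $Y_{j'}^\perp$. The image of $Y_{j'}^\perp$ in $H^1(F^+,W_{j'-j}(1))$ then comes from $H^0(F^+,W_j(1))$. So a submodule of $Y_{j'}^\perp$ of bounded colength comes from $H^1(F^+,W_j(1))$. Its preimages lie in $Y_j^\perp$, because $Z_v/2^{j'}\to Z_v/2^j$ is surjective. Thus $\ell(Y_{j'}^\perp)\leq\ell(Y_j^\perp)+C$, and (3) gives
$$\ell(Y_N[2^{j'}])-\ell(Y_N[2^j])\leq(j'-j)s+C_1$$
for a constant $C_1$. Take $j=C$ and $j'=C+C_1+1$. Then at most $s$ cyclic summands of $Y_N$ have length at least $j'$. So $2^{j'}Y_N$ is generated by $s$ elements, and the proposition follows.

\sect{4. Proof of the Lifting Theorem}

We need a version of Hensel's lemma along a curve. The case of a single point is [T3] \S2.2.

\head{Lemma 4.1.} Let $X$ be the closed subspace of the closed unit polydisc ${\bf B}^d$ defined by finitely many $f_\alpha\in\OO\langle x_1,\ldots,x_d\rangle$. Let $\xi\in A^d$ satisfy $f_\alpha(\xi)\equiv0$ modulo $2^{2C+2}$. Suppose that for every classical $z\in D$, the Jacobian matrix at $\xi(z)$ has at least $d-s$ elementary divisors which divide $2^C$. Let $P_0,P_1\in X(E)$ satisfy $P_i\equiv\xi(i)$ modulo $2^{C+1}$. Then any irreducible component $X'$ of $X$ which has dimension at least $s$ and contains $P_0$ also contains $P_1$.

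\head{Proof.} For each minor $\beta$ of size $d-s$ of the Jacobian matrix, let $D_\beta\subset D$ be the rational subdomain on which this minor has the largest absolute value. These subdomains cover $D$.

Over $D_\beta$, let $f_\beta$ be the corresponding $d-s$ equations. Write their Jacobian matrix as $(J,J')$, where $J$ is the chosen square block. By maximality, $2^CJ^{-1}$ and $J^{-1}J'$ are integral. Substituting $x=\xi+2^{C+1}(y,y')$, we get
$$2^{-C-1}J^{-1}f_\beta\equiv y+J^{-1}J'y'\pmod2.$$
So on the tube $|y|,|y'|\leq1$, the equations $f_\beta=0$ express $y$ as an analytic function of $(z,y')\in D_\beta\times{\bf B}^s$.

Put
$$Z=\{(z,x)\in D\times X':\ |x-\xi(z)|\leq|2|^{C+1}\}.$$
This is open in $D\times X'$, so all its components have dimension at least $s+1$. Over a connected component $D'$ of $D_\beta$, it is a closed subspace of the smooth connected space $D'\times{\bf B}^s$, which has dimension $s+1$. Hence over $D'$ it is either empty or the whole space. It is nonempty over $z=0$, and $D$ is connected. So the second case holds for every $D'$. In particular $X'$ contains every point of $X$ in the tube over $z=1$.

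\bigskip
We now fix $N$, large compared with all the constants, and let $m$ tend to infinity.

Let $\Gamma_m$ be the Galois group of the maximal pro-$2$ extension of $F^+$ unramified outside $2\infty Q_m$. Let $\Gamma_\emptyset$ be its analogue without $Q_m$. Lifts of fixed generators of $\Gamma_\emptyset$, together with the $\tau_q$, generate $\Gamma_m$. So we have surjections $\FF\to\Gamma_m$ from a fixed free pro-$2$ group of finite rank, all compatible with one surjection onto $\Gamma_\emptyset$.

Choose lifts to $\FF$ of the $\phi_q$ and of fixed generators of the $G_v$ $(v|2\infty)$. Pass to a subsequence along which these lifts, and the kernels of $\FF\to\Gamma_m$, have eventually constant images in each finite quotient of $\FF$. We obtain a limit quotient $\Gamma_\infty$ of $\FF$, with maps $G_v\to\Gamma_\infty$ and commuting elements $\phi_q,\tau_q$. Its quotient by the normal subgroup generated by the $\tau_q$ is $\Gamma_\emptyset$. Any homomorphism from $\Gamma_\infty$ to a finite group factors through $\Gamma_m$ for all large $m$, compatibly with the local data.

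For $m\leq\infty$, let $R_m^0$ be the universal deformation ring of the trivial $n$-dimensional determinant of the image of $G_F$ in $\Gamma_m$ ([Ch] \S3), subject to two conditions. The determinant is conjugate self-dual with multiplier $\epsilon^{1-n}$. The left side of (2), multiplied by any group element, has trace zero.

Let $S=\OO[[d_{q,i}-1]]$, with $q\in Q$ and $1\leq i\leq n$, and let $\fa$ be its augmentation ideal. Let $R_m$ be the quotient of $R_m^0\widehat\otimes S[[\alpha_{q,i}-1]]$ by the conditions that $\phi_q$, $\tau_q$ and $\phi_q\tau_q$ have the characteristic polynomials
$$\prod_i(T-\alpha_{q,i}),\qquad\prod_i(T-d_{q,i}),\qquad\prod_i(T-\alpha_{q,i}d_{q,i}),$$
respectively. Write $R=R_\infty$ and $R^0=R_\infty^0$. All the $R_m$ are quotients of one complete Noetherian local ring. For each $l$, we have $R_m/\fm^l=R/\fm^l$ when $m$ is large, where $\fm$ is the maximal ideal.

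The ring $R$ is finite over $R^0$. The map on spectra is surjective, because commuting matrices can be triangularized simultaneously. The matrix $\rho_i(\phi_q)$ is congruent to $\gamma_a(i)$ modulo $2^N$, so it has distinct eigenvalues. We enlarge $E$ to contain them. The points of $R$ above $\rho_i$ are then the orderings of these eigenvalues. They lie above $\fa$, and they have the same completed local ring as the point $\rho_i$ of $R^0$.

\head{Lemma 4.2.} The module of continuous differentials $\Omega_{R/S}$ vanishes at every point above $\rho_0$ or $\rho_1$.

\head{Proof.} Since $\rho_i$ is absolutely irreducible, a tangent vector is a conjugate self-dual first order deformation of $\rho_i$ ([Ch] Theorem 2.22). The element $\tau_q$ is diagonal in an eigenbasis of $\phi_q$, with entries $d_{q,1},\ldots,d_{q,n}$. If the tangent vector is trivial on $S$, the deformation therefore factors through $\Gamma_\emptyset$. It is ordinary by (2), and it is crystalline because the weights differ by at least $2$. So it defines a class in $H^1_f(F^+,{\rm ad}\,\rho_i)$.

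The main theorem of [T2], which extends [NT1], says that this group vanishes if $\rho_i$ is automorphic and is irreducible on $G_{F(\zeta_{2^\infty})}$. The irreducibility follows from (i), as in the proof of (B). For $\rho_1$, we apply the theorem over the extension given by (iv), and use that restriction is injective.

\bigskip
By Lemma 4.2 and prime avoidance, we can fix an element $\eta$ of the zeroth Fitting ideal of $\Omega_{R/S}$ which is nonzero at all these points.

\head{Lemma 4.3.} Let $B$ be an Artin quotient of $R$, and let $\lambda:R\to B$ be the projection. For large $m$, regard $\lambda$ as a map $R_m\otimes_SB\to B$, with kernel $I$. Then there is an element $u\in R_m\otimes_SB$ with $uI=0$ and $\lambda(u)=\lambda(\eta)$.

\head{Proof.} For large $m$, we have $I/I^2=\Omega_{R_m/S}\otimes B=\Omega_{R/S}\otimes B$. The Fitting ideal of $I$ annihilates $I$. It maps onto the Fitting ideal of $I/I^2$ over $B$, which contains $\lambda(\eta)$.

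\bigskip
Next we introduce automorphic forms. Take the unitary group in $n$ variables for $F/F^+$ which is compact at infinity and quasi-split at all finite places. Consider its algebraic automorphic forms over $\OO$ of the weight determined by the $h_{v,a}$, with the following level.

At $v|2$, take the matrices which are upper triangular unipotent modulo the $b$-th power of the maximal ideal. At $q\in Q_m$, take the kernel of the map from the Iwahori subgroup onto $(\Z/2^m)^n$. At the other places, take a hyperspecial subgroup.

Let $M_m$ be the ordinary part of this space, localized at the maximal ideal of the Hecke algebra given by the trivial residual determinant. Define $M_m'$ in the same way with Iwahori level at $Q_m$, and $M_\emptyset$ with hyperspecial level at $Q_m$. We use the following known facts.

\medskip
(F1) The choice of $b$ makes all arithmetic stabilizers trivial. So $M_m$ is free over the quotient $\OO[(\Z/2^m)^{n|Q|}]$ of $S$, acting by diamond operators, and $M_m/\fa M_m\cong M_m'$. ([NT1] \S4.)

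(F2) The ring $R_m$ acts on $M_m$, with the $\alpha_{q,i}$ acting by the Iwahori--Hecke operators ([NT1] \S4). The equations (2) hold because the Galois representations of ordinary forms are ordinary ([Ge] \S\S2--3, [T1] Theorem 2.4). The proof of this in [T1] uses only local-global compatibility above $2$ and weak admissibility, so it does not require the base change to $\GL_n$ to be cuspidal.

(F3) There is an integer $N_0$, depending only on $n$, with the following property. For $j\leq m$, the element $\prod_q\prod_{i\not=i'}(\alpha_{q,i}-\alpha_{q,i'})^{N_0}$ maps $M_m'/2^j$ into the submodule generated by $M_\emptyset/2^j$ under the Iwahori--Hecke operators. ([NT1] Proposition 3.1, applied at each $q$.)

(F4) The representation $\rho_0$ occurs in $M_\emptyset$. Conversely, an irreducible representation which occurs in $M_\emptyset$ is automorphic. This is the descent and base change of [La], together with the fact that an automorphic representation whose Galois representation is crystalline and ordinary is itself ordinary ([Ge] \S5).

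\medskip
Let $\fp_0$ be any point of $R$ above $\rho_0$. The local components at $Q_m$ of the automorphic representation attached to $\rho_0$ are irreducible unramified principal series. So every ordering of the Frobenius eigenvalues occurs in their Iwahori invariants. Hence for large $m$ there is a primitive $R_m$-eigenvector
$$w_m\in M_m',$$
whose eigenvalues converge to $\fp_0$ as $m\to\infty$.

\head{Lemma 4.4.} The completed local ring of $R$ at $\fp_0$ has dimension $n|Q|$.

\head{Proof.} By Lemma 4.2, it is a quotient of the completion of $S$ at $\fa$. So it suffices to prove the following. If $y\in S$, $h\in R$, $h(\fp_0)\not=0$ and $yh\in\fa^iR$, then $y\in\fa^i$.

Fix $j$. Apply Lemma 4.3 to the quotient $B=\OO/2^j$ of $R/\fp_0$, and lift $u$ to $R_m$. If $\mathfrak n$ is the kernel of $R_m\to B$, then $u\mathfrak n\subset(\fa,2^j)$. So $u^i\mathfrak n^i\subset(\fa^i,2^j)$. The ideal $\mathfrak n^i$ contains a power of $\fm$ which is independent of $m$. For large $m$, and a suitable lift of $h$ to $R_m$, it follows that $yhu^i$ kills $M_m/(\fa^i,2^j)$.

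This module is free over $S/(\fa^i,2^j)$ by (F1). Modulo $(\fa,2^j)$, the operator $hu^i$ multiplies $w_m$ by $(h\eta^i)(\fp_0)\not=0$. So for large $j$ its matrix has an entry $x_j\in S$ whose image in $S/\fa=\OO$ has valuation bounded independently of $j$. We have $yx_j\in(\fa^i,2^j)$. A limit point $x$ of the $x_j$ satisfies $x\notin\fa$ and $yx\in\fa^i$. Since $\fa^i$ is primary, $y\in\fa^i$.

\head{Lemma 4.5.} There is a prime ideal $\mathfrak P$ of $R$ which is contained in a point $\fp_0$ above $\rho_0$ and in a point $\fp_1$ above $\rho_1$.

\head{Proof.} Consider the homomorphisms $\FF\to\PP$ with the same multiplier and the same map to $\{1,\jmath\}$ as $\rho_0$. They are parametrized by a polydisc ${\bf B}^d$. The coordinates are the matrix entries of the images of the generators, some of them translated and divided by $\varpi$. Let $X\subset{\bf B}^d$ be defined by the relations of $\Gamma_\infty$ and by (2).

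The representations $\rho_i$ give points $P_i\in X(E)$. Lifting the values of $r$ on the generators gives $\xi\in A^d$, which satisfies the equations modulo $2^N$. We have $P_i\equiv\xi(i)$ modulo $2^{N-1}$.

The kernel of the Jacobian matrix at $\xi(z)$ modulo $2^N$ maps to the module $Y$ of \S3 for large $m$. The kernel of this map is killed by $\varpi$. So Proposition 3.1 gives the hypothesis of Lemma 4.1 on the elementary divisors.

Over an Artin local $E$-algebra, a conjugate self-dual deformation of the determinant of $\rho_0$ comes from a $\GG_n$-valued lift of $\rho_0$, unique up to conjugation by $\GL_n$. The stabilizer is finite. The trace form of (2) is equivalent to (2), by irreducibility. So by Lemma 4.4, the space $X$ has dimension $n^2+n|Q|=s$ at $P_0$.

By Lemma 4.1, some irreducible component $X'$ of $X$ contains $P_0$ and $P_1$. The kernel of $R^0\to\OO(X'_{\rm red})$ is a prime ideal contained in the points $\rho_0$ and $\rho_1$. Take a prime $\mathfrak P$ of $R$ above it, and apply the going-up theorem.

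\head{Proof of Theorem 2.1.} Suppose that $\rho_1$ does not occur in $M_\emptyset$. Then some polynomial in the traces of finitely many elements of $\FF$ kills $M_\emptyset$ and is nonzero at $\rho_1$. Its product with the element in (F3) kills $M_m'/2^j$ for all $j\leq m$. Let $\beta\in\OO$ be the value of this product at $\fp_1$. We have $\beta\not=0$.

Put $R'=R/\mathfrak P$. Fix a large $l$, and apply Lemma 4.3 to $B=R'/\fm^l$. For large $m$, the module $M_m\otimes_SB$ is free over $B$, and $u$ acts on it by a matrix $\Phi$. Since $u-\lambda(u)\in I$, we have
$$\Phi^2=\eta\Phi.$$

Modulo $\fp_1$, the module $M_m\otimes_SB$ becomes $M_m'/\varpi^l$, and $R_m$ acts on the image of $\Phi$ through $\fp_1$. So $\beta\Phi\equiv0$ modulo $\fp_1$. Taking powers, we get
$$\beta^i\eta^{i-1}\Phi=(\beta\Phi)^i\equiv0\pmod{\fp_1^i}\qquad(i\geq1).\eqno(4)$$
Modulo $\fp_0$, the matrix $\Phi$ multiplies $w_m$ by $\eta(\fp_0)\not=0$. So $\Phi$ has an entry whose value at $\fp_0$ has valuation bounded independently of $l$.

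Lift these entries to $R'$, and let $x$ be a limit point as $l\to\infty$. Then $x(\fp_0)\not=0$. By (4), we have $\beta^i\eta^{i-1}x\in\fp_1^i$ for every $i$. Since $\beta\eta\notin\fp_1$, the element $x$ lies in every power of the maximal ideal of the Noetherian local domain $R'_{\fp_1}$. Hence $x=0$, a contradiction.

So $\rho_1$ occurs in $M_\emptyset$, and it is automorphic by (F4). Descending through the solvable extensions made in \S2 proves the theorem.

\sect{5. The $L$-function of $\Sym^k{\rm Kl}_2$}

We now prove Theorem 0.1. For $k=3$ the representation is a twist of the quadratic character of conductor $3$, and for $k=5$ it comes from a cusp form of weight $3$ ([PTV], [FSY] \S1). So we assume $k\geq7$, and write $V=V_{k,2}$.

By Proposition 1.1, $V$ is irreducible. By (b) and (d), it is crystalline at $2$, and the characteristic polynomial of its crystalline Frobenius is given by $L_2(k,s)$. Haessig proves that for odd $k$ the coefficient of $2^{-js}$ in $L_2(k,s)$ has $2$-adic valuation $j(j-1)$ ([H] Theorem 1.1, which rests on a theorem of Buzzard and Kilford). So the Frobenius slopes of $V$ are $2,4,\ldots,2n$, and they coincide with its Hodge--Tate weights. By weak admissibility, $V(2)$ is upper triangular on inertia at $2$, with diagonal
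$$(1,\epsilon^{-2},\ldots,\epsilon^{-2(n-1)}).$$

The automorphic representation to which we compare $V$ comes from the case $k=7$. Yun [Y] proves that $V_{7,2}$ is a twist of $\Sym^2\rho_g$. Here $g$ is a newform of weight $3$ and level $525$, and $\det\rho_g=\chi\epsilon^{-2}$ with $\chi$ of order $4$.

Apply Proposition 1.1, (c) and the previous paragraph to $k=7$. The projective image and the determinant of $\rho_g$ are pro-$2$ groups, so $\rho_g$ has pro-$2$ image. The Zariski closure of the image contains ${\rm SL}_2$. Inertia at each odd prime has finite image. Finally, $\rho_g$ is ordinary at $2$, with diagonal $(1,\epsilon^{-2})$ on inertia. In particular $g$ has no complex multiplication. So by the theorem of Newton and Thorne [NT2], $\Sym^{n-1}\rho_g$ is attached to a cuspidal automorphic representation of $\GL_n({\bf A}_\Q)$.

Let $F$ be the abelian CM field generated by $\sqrt{-1}$, $\sqrt{-7}$ and the field cut out by $\chi$. Take an elliptic curve over $\Q$ with complex multiplication by $\Q(\sqrt{-7})$, a field in which $2$ splits. Its first cohomology gives a character $\omega:G_F\to\Z_2^\ast$ with $\omega\omega^c=\epsilon^{-1}$. On an open subgroup of inertia, $\omega$ is trivial at each odd place, and it equals $1$ or $\epsilon^{-1}$ at each place above $2$. Put
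$$\rho_0=\Sym^{n-1}\rho_g|_{G_F}\otimes\omega^{1-n},\qquad\rho_1=V(2)|_{G_F}\otimes\omega^{1-n}.$$

Before the twist by $\omega^{1-n}$, both representations are self-dual with multiplier $\epsilon^{2-2n}$. So $\rho_i^c\cong\rho_i^\vee\otimes\epsilon^{1-n}$. Hypotheses (i)--(iii) of Theorem 2.1 hold by Proposition 1.1, (c) and the discussion above. The representation $\rho_0$ is automorphic by solvable base change. By (d) and irreducibility, $\rho_1$ becomes automorphic over a CM extension. Thus $\rho_1$ is automorphic by Theorem 2.1.

We remove the twist and descend from $F$ to $\Q$, by [BLGGT] Lemmas 2.2.1 and 2.2.2. This shows that $V$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n({\bf A}_\Q)$. Let $\pi_k$ be its unitary normalization, which is self-dual by (a). By (d) and local-global compatibility, we have
$$L(V_k,s)=L(\pi_k,s-n-1),$$
with equality of the Euler factors at all primes. This function is entire by the theorem of Godement and Jacquet. The formula for $\zeta_k(s)$ follows from (b). This completes the proof of Theorem 0.1.

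\bigskip\bigskip
\noindent{\bf References}
\parindent=0pt \parskip=6pt

[ACC] P. Allen et al., {\it Potential automorphy over CM fields}, Ann. Math. 197 (2023), 897--1113.

[AGV] V. Arnold, S. Gusein-Zade and A. Varchenko, {\it Singularities of differentiable maps II}, Birkh\"auser (1988).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, {\it Potential automorphy and change of weight}, Ann. Math. 179 (2014), 501--609.

[Ch] G. Chenevier, {\it The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations 1, Cambridge Univ. Press (2014), 221--285.

[CHT] L. Clozel, M. Harris and R. Taylor, {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IHES 108 (2008), 1--181.

[FSY] J. Fres\'an, C. Sabbah and J.-D. Yu, {\it Hodge theory of Kloosterman connections}, Duke Math. J. 171 (2022), 1649--1747.

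[FW] L. Fu and D. Wan, {\it $L$-functions of symmetric products of the Kloosterman sheaf over $\Z$}, Math. Ann. 342 (2008), 387--404.

[Ge] D. Geraghty, {\it Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019), 1341--1427.

[H] C. D. Haessig, {\it Kloosterman sums and Hecke polynomials in characteristics 2 and 3}, arXiv:2012.00570.

[HS] K. Hulek, J. Spandaw, B. van Geemen and D. van Straten, {\it The modularity of the Barth--Nieto quintic and its relatives}, Adv. Geom. 1 (2001), 263--289.

[I] Y. Ihara, {\it Profinite braid groups, Galois representations and complex multiplications}, Ann. Math. 123 (1986), 43--106.

[K] N. Katz, {\it Exponential sums and differential equations}, Princeton Univ. Press (1990).

[La] J.-P. Labesse, {\it Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press (2011), 429--470.

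[NSW] J. Neukirch, A. Schmidt and K. Wingberg, {\it Cohomology of number fields}, 2nd ed., Springer-Verlag (2008).

[NT1] J. Newton and J. Thorne, {\it Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023), 1919--1967.

[NT2] J. Newton and J. Thorne, {\it Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IHES 134 (2021), 117--152.

[P] L. Pan, {\it The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022), 1031--1169.

[PT] S. Patrikis and R. Taylor, {\it Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015), 207--229.

[PTV] C. Peters, J. Top and M. van der Vlugt, {\it The Hasse zeta function of a K3 surface related to the number of words of weight $5$ in the Melas codes}, J. Reine Angew. Math. 432 (1992), 151--176.

[SGA 7] P. Deligne and N. Katz, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer-Verlag (1973).

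[T1] J. Thorne, {\it Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015), 785--870.

[T2] J. Thorne, {\it On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).

[T3] J. Thorne, {\it Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186.

[Y] Z. Yun, {\it Galois representations attached to moments of Kloosterman sums and conjectures of Evans}, with an appendix by C. Vincent, Compos. Math. 151 (2015), 68--120.

\end{document}
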